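\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\I}{\mathbf I}
\newcommand{\J}{\mathbf J}
\newcommand{\aff}{\mu_{\mathcal A}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\diam}{diam}

\title{The critical exponent in the Oberlin condition\\ for smooth submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every smooth submanifold of $\R^n$, of any dimension and codimension, we determine the exponents for which some nonzero measure on it satisfies Oberlin's affine curvature condition. The critical exponent is the reciprocal of a Newton distance associated to frames of vector fields, and it is attained whenever it is positive. No nondegeneracy or algebraic hypothesis is needed. Near generic points we also decide whether a largest such measure exists, and we construct it when it does. This extends a theorem of Gressman, which treats the largest exponent permitted by the dimensions and proves sufficiency for polynomial and real analytic immersions. The proof combines an extremal choice of frame, a B\'ezout-type bound for arbitrary smooth functions, and the semicontinuity of log canonical thresholds.
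\end{abstract}

\section{Introduction}

Let $f:\M\to\R^n$ be a smooth immersion of a $d$-dimensional manifold. A nonnegative Borel measure $\mu$ on $\M$ satisfies the Oberlin condition with exponent $\alpha>0$ if
\begin{equation}\label{oberlin}
\mu(f^{-1}(K))\le C|K|^\alpha
\end{equation}
for all compact convex $K\subset\R^n$. Oberlin \cite{O1,O2} observed that an $L^p\to L^q(\mu)$ Fourier restriction estimate forces \eqref{oberlin} with $\alpha=q/p'$, and that an $L^p\to L^q$ convolution estimate forces it with $\alpha=1/p-1/q$. The best possible $\alpha$ therefore limits both kinds of estimate, whatever measure is placed on $\M$.

Gressman \cite{G1} found the largest exponent which can occur for given $d$ and $n$. Let $Q$ be the least possible sum of the degrees of $n$ distinct nonconstant monomials in $d$ variables. He proved that no nonzero measure satisfies \eqref{oberlin} with $\alpha>d/Q$, and he constructed an affine invariant measure $\aff$ which dominates every measure satisfying \eqref{oberlin} with $\alpha=d/Q$. He also showed that $\aff$ is nonzero in suitable examples and that it satisfies \eqref{oberlin} itself, globally when $f$ is polynomial and locally when $f$ is real analytic. This measure generalizes affine arclength and affine hypersurface measure, and its nonvanishing serves as a definition of well-curvedness in restriction theory \cite{CLMP,DMV}.

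Two questions remain. First, $\aff$ vanishes identically on many submanifolds which are far from flat, and for these the theorem says only that the exponent $d/Q$ is not attained. In \cite{G2}, where the theory is extended to polynomial nonconcentration inequalities, the lower exponents are described by a Frostman lemma: a nonzero measure exists exactly when a certain weighted Hausdorff measure is positive. The density of that measure is computed only at the top exponent. Second, the proofs of sufficiency count solutions of algebraic or analytic systems and do not apply to $C^\infty$ immersions. In related work on Radon-like transforms \cite{G3,G4}, smooth data are reached by approximation, with an $\epsilon$ loss in the exponents.

This paper finds the sharp exponent, endpoint included, for every smooth immersion. A \emph{frame} is a $d$-tuple $X=(X_1,\dots,X_d)$ of smooth, pointwise independent vector fields on a nonempty open subset of $\M$. The fields need not commute. For a word $I=(i_1,\dots,i_m)$ in the letters $1,\dots,d$, put $X_I=X_{i_1}\cdots X_{i_m}$. For a tuple $\I$ of words, let $\deg\I\in\Z_{\ge0}^d$ record how often each letter occurs. The \emph{Newton polyhedron} $\N(X)$ is the convex hull of the orthants $\deg\I+[0,\infty)^d$, where $\I=(I_1,\dots,I_n)$ ranges over the tuples of nonempty words of length at most $n$ for which
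\[ \det(X_{I_1}f,\dots,X_{I_n}f)\not\equiv0 \]
on the domain of $X$. The \emph{Newton distance} is $\delta(X)=\inf\{t:(t,\dots,t)\in\N(X)\}$, which is infinite if $\N(X)$ is empty. The \emph{height} at $p\in\M$ is
\[ h(p)=\inf_{V\ni p}\ \sup\{\delta(X): X\text{ is a frame on an open subset of }V\}, \]
where $V$ ranges over the neighborhoods of $p$. Only finitely many polyhedra are possible for given $d$ and $n$. Hence $h$ takes finitely many values, each rational or infinite, and its sublevel sets are open.

\begin{theorem}\label{main}
Let $f:\M\to\R^n$ be a smooth immersion, let $\alpha>0$, and put $\M_\alpha=\{p:h(p)\le1/\alpha\}$. Call a measure admissible if it satisfies \eqref{oberlin} with exponent $\alpha$.
\begin{enumerate}
\item\label{nec} Every admissible measure vanishes on $\M\setminus\M_\alpha$.
\item\label{suff} Every nonempty open subset of $\M_\alpha$ contains a nonempty open set $U$ on which Lebesgue measure, in local coordinates, is admissible.
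\item\label{max} The set $U$ can be chosen so that one of the following holds.
\begin{enumerate}
\item For some frame $X$ on $U$, the point $(1/\alpha,\dots,1/\alpha)$ lies on a compact face of $\N(X)$. The affine invariant measure $\mu_X$ of \eqref{mux} is comparable to Lebesgue measure on $U$ and satisfies \eqref{oberlin} with a constant $C_{d,n}$. Every $\mu$ satisfying \eqref{oberlin} with constant $C$ obeys $\mu\le C_{d,n}C\mu_X$ on $U$.
\item No frame on an open subset of $U$ has this property, and no admissible measure on $U$ dominates all the others up to constant factors.
\end{enumerate}
\item\label{analytic} If $\M$ is connected and $f$ is real analytic, then $h$ is constant.
\end{enumerate}
In particular, $\M$ carries a nonzero admissible measure if and only if
\[ \alpha\le\alpha(\M):=\frac1{\min_{p\in\M}h(p)}. \]
\end{theorem}

At the top exponent the theorem takes the following form.

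\begin{corollary}\label{cor}
For every smooth immersion, $\alpha(\M)\le d/Q$, with equality if and only if $\aff\ne0$. If $\aff=0$, then $\alpha(\M)\le d/Q-\epsilon_{d,n}$ for some $\epsilon_{d,n}>0$ depending only on $d$ and $n$. Moreover, every point outside a closed nowhere dense set has a neighborhood on which $\aff$ satisfies \eqref{oberlin} with $\alpha=d/Q$.
\end{corollary}

An exceptional set is unavoidable in the smooth category. On the curve $(t,e^{-1/t}\sin t^{-2})$, of a type considered by Sj\"olin \cite{Sj}, the arc $0<t<r$ has affine length comparable to $e^{-1/(3r)}$ and lies in a rectangle of area $2re^{-1/r}$. We do not determine the smallest possible exceptional set. Parts \ref{suff} and \ref{max} are local, so they complement the global statements of \cite{G1} at $\alpha=d/Q$ and do not replace them.

Several ingredients are borrowed. Heights defined by optimizing a Newton distance go back to Varchenko \cite{V}, and Newton polyhedra built from words in vector fields appear in Tao and Wright \cite{TW}. The density $\mu_X$ and the differential inequalities of Section \ref{diffsec} are weighted versions of constructions in \cite{G1}; see also \cite{G4}, where adapted flags of subspaces form part of the hypotheses. The extremal choice of frame is modeled on Kempf's optimal destabilizing flags \cite{K}. The use of log canonical thresholds was suggested by the resemblance between \eqref{oberlin} and the stability thresholds of Fujita and Odaka \cite{FO}.

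Section \ref{framesec} attaches a curvature tensor to a weighted frame and shows that the tensor of an extremal frame is semistable. Section \ref{suffsec} deduces Parts \ref{suff} and \ref{max}. Section \ref{necsec} proves Parts \ref{nec} and \ref{analytic} and Corollary \ref{cor}; the difficulty there is that a measure may live on a fractal set near which all the relevant frames degenerate. Section \ref{appendix} proves the bound on the number of solutions of smooth systems which takes the place of B\'ezout's theorem.

\section{Weighted frames and affine curvature}\label{framesec}

\subsection{Nonconcentration functionals}

It is convenient to work in the generality of \cite{G2}. Let $F:\M\to\R^D$ be smooth, let $L$ be a $k$-linear map from $\R^D$ to a Euclidean space, and suppose that
\[ \Phi(x_1,\dots,x_k)=L(F(x_1),\dots,F(x_k)) \]
vanishes on the diagonal. Put $\Sc(E)=\sup_{E^k}|\Phi|$ and $s=1/\alpha$, and consider the condition
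\begin{equation}\label{noncon}
\mu(E)\le C_\mu\,\Sc(E)^{1/s}\qquad\text{for all compact }E.
\end{equation}
The case of interest is $F=(1,f)$, $D=k=n+1$, $L=\det$. If $K$ is the convex hull of $f(E)$, then $\Sc(E)\le n!\,|K|$. Cramer's rule, applied to a simplex of maximal volume, gives $|K|\le2^n\Sc(E)$. Thus \eqref{noncon} is equivalent to \eqref{oberlin}. We prove Theorem \ref{main} for \eqref{noncon} in general, with $C_{d,n}$ replaced by a constant depending on $d,k,D$. In particular, the theorem identifies the exponents for which the nonconcentration inequalities of \cite[Theorem 3]{G2} hold nontrivially.

For a $k$-tuple $\I$ of possibly empty words, write
\[ X_\I\Phi(x)=L(X_{I_1}F(x),\dots,X_{I_k}F(x)). \]
Call $\I$ \emph{short} if all its words have length less than $D$. The \emph{type} of $X$ at $x$ is
\[ \B_x(X)=\{\deg\I:\I\text{ is short and }X_\I\Phi(x)\ne0\}. \]
There are finitely many possible types. A \emph{weight} is a vector $w\in(0,\infty)^d$. We write $|w|=\sum_i w_i$ and $w(\I)=w\cdot\deg\I$, and use the notation $u(\I)$ in the same way for any $u\in\R^d$. By the minimax theorem, the Newton distance of the polyhedron generated by a type $\B$ is
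\[ \delta(\B)=\sup_w\ \min_{\beta\in\B}\frac{w\cdot\beta}{|w|},\qquad \min\emptyset=\infty. \]
Let $\N(X)$ be generated by $\B(X)=\bigcup_x\B_x(X)$, put $\delta(X)=\delta(\B(X))$, and define $h$ as before. For the determinant, $X_\I\Phi$ vanishes unless exactly one word is empty, so these definitions agree with those of the introduction. Restricting a frame can only increase $\delta$. Hence $\delta(X)\le h(p)$ whenever $p$ lies in the domain of $X$.

A function is \emph{flat} at $x$ if it vanishes there to infinite order. If a smooth function vanishes at $x$ without being flat, then one of its derivatives vanishes at $x$ and has nonzero gradient there. Consequently:
\begin{equation}\label{flat}
\begin{gathered}
\text{off a countable union of smooth hypersurfaces,}\\
\text{a smooth function is flat at each of its zeros.}
\end{gathered}
\end{equation}
Given a frame, write $[X_i,X_j]=\sum_lc_{ij}^lX_l$. Consider the countable family consisting of the $c_{ij}^l$, the components of all the $X_\I\Phi$, and all minors of the matrix with columns $X_IF$. Call $x$ \emph{generic} for $X$ if every member of this family which vanishes at $x$ is flat there.

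\begin{lemma}\label{short}
If $x$ is generic and $X_\I\Phi(x)\ne0$, then $w(\I)\ge\min_{\beta\in\B_x(X)}w\cdot\beta$ for every weight $w$.
\end{lemma}
\begin{proof}
Order words by weight, then by length, then lexicographically. Call $I$ new if $X_IF(x)$ is not in the span of the vectors $X_JF(x)$ with $J$ earlier than $I$. Suppose that $I$ is not new, and let $J_1,\dots,J_r$ be the new words preceding it. Solving for the coefficients in $r$ suitable rows gives $X_IF=\sum_l c_lX_{J_l}F+R$ near $x$, where the $c_l$ are smooth and each component of $R$ is a quotient of minors which vanishes at $x$. Thus $R$ is flat at $x$. Applying $X_i$ shows that the word $iI$ is not new either.

So every terminal segment of a new word is new. There are at most $D$ new words, so each has length less than $D$. Every $X_IF(x)$ is a combination of vectors $X_JF(x)$ with $J$ new and of no greater weight. The lemma follows from the multilinearity of $L$.
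\end{proof}

\subsection{The curvature tensor and its associated measure}

Fix a weight $w$ and a number $q>0$. We say that $X$ has \emph{order at least $q$} at $x$ if $X_\I\Phi(x)=0$ whenever $w(\I)<q$. Its \emph{curvature tensor} is the finite array
\[ \A(x)=\big(X_\I\Phi(x)\big)_{w(\I)=q}, \]
equipped with the Euclidean norm. Let $G_w$ be the group of invertible real matrices $B$ with $B_{il}=0$ unless $w_i=w_l$. It acts on such arrays letter by letter:
\[ (B\A)_\I=\sum_\J B_{i_1j_1}\cdots B_{i_mj_m}\A_\J. \]
Here $i_1,\dots,i_m$ are the letters of $\I$, and $\J$ ranges over tuples whose words have the same lengths as those of $\I$. Orthogonal matrices act isometrically.

Suppose that $X$ has order at least $q$ at $x$. Let $Y_i=\sum_{w_l\le w_i}b_{il}X_l$ be another frame, and let $B\in G_w$ be the block diagonal part of $(b_{il}(x))$. Expand $Y_\I\Phi$ by the Leibniz rule. A term has weight less than $w(\I)$ if it contains a differentiated coefficient, or a coefficient $b_{il}$ with $w_l<w_i$. Hence $Y$ has order at least $q$ at $x$, and
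\begin{equation}\label{tensor}
Y_\I\Phi(x)=(B\A(x))_\I\qquad\text{when }w(\I)=q.
\end{equation}
The same calculation applies if different frames of this form are used for different letters of $\I$. Each letter is then acted on by its own matrix.

Let $\nu_X$ be the smooth measure which gives unit volume to the frame $X$. When $q=s|w|$, define
\begin{equation}\label{mux}
d\mu_X=\Big[\inf_{B\in G_w}\frac{\|B\A\|^{1/s}}{|\det B|}\Big]\,d\nu_X.
\end{equation}
For the determinant, $\mu_X$ is unchanged by volume-preserving affine maps of $\R^n$.

For $\gamma\ge0$, call an array $\A$ \emph{$(s,\gamma)$-semistable} if, for some $c>0$,
\begin{equation}\label{stable}
\|B\A\|\ge c\,|\det B|^s\|B\|^{-\gamma}\qquad\text{for all }B\in G_w.
\end{equation}
The parameter $\gamma$ will account for extremal sets which are not small in every direction. Put
\[ \tau(u)=s(u_1+\dots+u_d)-\gamma\min_iu_i,\qquad u\in\R^d. \]
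This function is positively homogeneous and subadditive. The next lemma is a form of the Hilbert--Mumford criterion, with a compactness proof like the one in \cite[Section 2.1]{G4}.

\begin{lemma}\label{HM}
An array $\A$ is $(s,\gamma)$-semistable if and only if, for every orthogonal $O\in G_w$ and every $u\in\mathbb Q^d$, there is an $\I$ with $(O\A)_\I\ne0$ and $u(\I)\le\tau(u)$. In that case \eqref{stable} holds with a single constant for all arrays near $\A$.
\end{lemma}
\begin{proof}
Every $B\in G_w$ equals $O'\operatorname{diag}(e^{-u_i})O$ with $O,O'\in G_w$ orthogonal, and then \eqref{stable} reads
\[ \sum_\I e^{2\tau(u)-2u(\I)}|(O\A)_\I|^2\ge c^2. \]
If the criterion fails for $(O,u)$, replace $u$ by $tu$ and let $t\to\infty$ to see that \eqref{stable} fails. If the criterion holds, it holds for all real $u$ by continuity. Suppose then that the sum tends to zero along a sequence $(\A_j,O_j,u_j)$ with $\A_j\to\A$. We may assume that $O_j\to O$. Choose $\I_j$ by applying the criterion to $(O,u_j)$. Then $|(O_j\A_j)_{\I_j}|$ stays bounded below, a contradiction.
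\end{proof}

\subsection{A covering estimate}

We use exponential coordinates
\[ \phi_x(t)=\exp(t_1X_1)\circ\dots\circ\exp(t_dX_d)(x), \]
in which $\partial_t^\beta(g\circ\phi_x)(0)=X_d^{\beta_d}\cdots X_1^{\beta_1}g(x)$. More generally, if each variable of $\Phi$ is moved away from $x$ by a composition of flows of the $X_i$, then the Taylor coefficients in the flow times are constant multiples of the $X_\I\Phi(x)$.

\begin{lemma}\label{cover}
Suppose that $\mu$ satisfies \eqref{noncon} and that $q=s|w|$. On the set where $X$ has order at least $q$, one has $\mu\le CC_\mu\mu_X$, where $C$ depends only on $d,k,w,q$.
\end{lemma}
\begin{proof}
Let $E$ be a compact subset of this set, and let $\Lambda=\max_E\|\A\|$. For small $r$ and $x\in E$, the box $R(x)=\phi_x(\{|t_i|\le r^{w_i}\})$ has $\nu_X$-measure at least $r^{|w|}$. A maximal disjoint family of these boxes therefore has at most $r^{-|w|}(\nu_X(E)+o(1))$ members as $r\to0$.

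If $y\in E$, then $R(y)$ meets some $R(x)$ in the family. So $y$ belongs to the compact set $R^*(x)$ of points reached from $x$ by a fixed sequence of $2d$ flows, each flow along $X_i$ lasting for time at most $r^{w_i}$ in either direction. By Taylor's theorem, $\Sc(R^*(x))\le Cr^q(\Lambda+o(1))$ uniformly in $x$. Apply \eqref{noncon} to each $R^*(x)$, sum, and let $r\to0$. This gives $\mu(E)\le CC_\mu\Lambda^{1/s}\nu_X(E)$.

Since $\A$ is continuous, it follows that $d\mu\le CC_\mu\|\A\|^{1/s}d\nu_X$ on the set in question. Finally apply this to the frames $BX$, with $B$ in a countable dense subset of $G_w$. These have tensors $B\A$ and volumes $|\det B|^{-1}\nu_X$.
\end{proof}

\subsection{Construction of an extremal frame}

The next lemma will be used twice, once with meager sets and once with the null sets of a measure. Fix a $\sigma$-ideal of \emph{negligible} subsets of $\M$ which contains all smooth hypersurfaces and does not contain $\M$. By \eqref{flat}, the nongeneric points of any frame form a negligible set. Say that a type $\B$ \emph{occurs} if, for some frame $X$, the set $\{x:\B_x(X)=\B\}$ is not negligible.

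\begin{lemma}\label{extremal}
Suppose that $\delta(\B)\le s$ for every type which occurs. Then there are a number $\gamma\ge0$, a frame $X$, a weight $w$ with $\min_i w_i=1$, and a nonnegligible set $A$ such that the following hold with $q=\tau(w)=s|w|-\gamma$.
\begin{enumerate}
\item[(i)] If $\B'$ occurs and $w'$ is any weight, then $\min_{\beta\in\B'}w'\cdot\beta\le\tau(w')$.
\item[(ii)] The functions $X_\I\Phi$ with $w(\I)<q$, and the functions $c_{ij}^l$ with $w_l>w_i+w_j$, are flat at every point of $A$.
\item[(iii)] The tensor $\A(x)$ is $(s,\gamma)$-semistable for every $x\in A$.
\end{enumerate}
If $\gamma=0$, then $(s,w)$ can be taken from a finite set depending only on $d,k,D$.
\end{lemma}
\begin{proof}
Minimize
\[ s|w|-\min_{\beta\in\B}w\cdot\beta \]
over the types $\B$ which occur and the weights with $\min_i w_i=1$. For each of the finitely many types, this is a nonnegative piecewise linear function on a finite union of closed polyhedra. So the minimum is attained, at some pair $(\B,w)$. Call its value $\gamma$. Then (i) holds by homogeneity, and $q=\min_{\beta\in\B}w\cdot\beta$. If $\gamma=0$, then $s=\delta(\B)$, and we may use a weight selected in advance for the type $\B$.

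Let $X$ be a frame for which $\B$ occurs, and let $A$ be the set of generic points at which $X$ has type $\B$. By Lemma \ref{short}, the $X_\I\Phi$ with $w(\I)<q$ vanish on $A$, and hence are flat there. We show that the remaining assertions fail only on a negligible subset of $A$, which we then discard.

Suppose that $w_l>w_i+w_j$ and that $c_{ij}^l\ne0$ on a nonnegligible subset of $A$. On the open set where $c_{ij}^l\ne0$, replace $X_l$ by $[X_i,X_j]$ and $w_l$ by $w_i+w_j$. Call the results $X'$ and $w'$. Each $X'_\I\Phi$ is a signed sum of terms $X_\J\Phi$ with $w(\J)=w'(\I)$, so $X'$ has order at least $q$ with respect to $w'$ on this subset of $A$. But $\min_i w'_i=1$ and $|w'|<|w|$, so $\tau(w')<q$. This contradicts (i), and (ii) follows by genericity.

Suppose that (iii) fails on a nonnegligible set. By Lemma \ref{HM} and countability, there is a single $u\in\mathbb Q^d$ such that, for all $x$ in a nonnegligible subset of $A$, some $O\in G_w$ satisfies
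\begin{equation}\label{destab}
(O\A(x))_\I=0\qquad\text{whenever }u(\I)\le\tau(u).
\end{equation}
The arrays for which such an $O$ exists form a semialgebraic set. By semialgebraic choice and cell decomposition \cite{BCR}, this set is a finite union of smooth manifolds on each of which $O$ can be chosen to depend smoothly on the array. These choices extend locally to smooth $G_w$-valued maps on the space of all arrays. Composing one of them with $\A$, we obtain a smooth function $O(x)$ on an open set such that \eqref{destab} holds on a nonnegligible subset of $A$.

Let $\B'$ be a type taken by the frame $O(x)X$ on a nonnegligible part of that subset. By \eqref{tensor}, every $\beta\in\B'$ satisfies either $w\cdot\beta>q$, or both $w\cdot\beta=q$ and $u\cdot\beta>\tau(u)$. For small $\eta>0$, the vector $w+\eta u$ is therefore a weight with
\[ \min_{\beta\in\B'}(w+\eta u)\cdot\beta>\tau(w)+\eta\tau(u)\ge\tau(w+\eta u). \]
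This again contradicts (i).
\end{proof}

\section{Sufficiency and maximal measures}\label{suffsec}

\subsection{Differential inequalities on compact sets}\label{diffsec}

The following lemma adapts the iteration of \cite[Lemma 4]{G1}. It differs in that the vector fields respect the weights and the functions need only be smooth.

\begin{lemma}\label{diff}
Let $X$ be a frame on an open set $V\subset\R^d$ which has order at least $q$ at every point. There is a nonempty open set $U$, with compact closure in $V$, such that for every compact $E\subset U$ of positive measure there is a continuous map $B:U\to G_w$ satisfying
\begin{equation}\label{three}
\|B\A\|\le C\Sc(E)\ \text{ a.e. on }E,\qquad \int_E\frac{d\nu_X}{|\det B|}\le C,\qquad \|B\|\le C'\diam E.
\end{equation}
Here $C$ depends only on $d,k,D,w,q$, and $C'$ is independent of $E$. If $F$ and $X$ are polynomial, then $U$ may be any open set with compact closure in $V$, provided $C$ may also depend on $F$ and $X$.
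\end{lemma}
\begin{proof}
Order the indices so that $w_1\le\dots\le w_d$, and fix an integer $N\ge q/w_1$. Let $r$ be the dimension of the span of $F(E)$, and choose $p_1,\dots,p_r\in E$ to maximize $|F(p_1)\wedge\dots\wedge F(p_r)|$. By Cramer's rule there are linear functionals $\ell_j$ such that the functions $g_j=\ell_j\circ F$ satisfy
\begin{equation}\label{expand}
F=\sum_{j=1}^rg_jF(p_j)\quad\text{and}\quad|g_j|\le1\qquad\text{on }E.
\end{equation}
Put $\ell_j=0$ and $g_j=0$ for $r<j\le D$. Fix $p\in E$ and let $\rho=\diam E$. Let $\G_0$ be the list consisting of the $g_j$ and the $d$ functions $(x_i-p_{(i)})/\rho$, where $p_{(i)}$ is the $i$th coordinate of $p$.

Given $\G_{j-1}$, consider the Riemannian metric $\mathfrak g_j=\sum_{g\in\G_{j-1}}dg^2$ on $V$. Apply the Gram--Schmidt process in this metric to $X_1,\dots,X_d$, obtaining an orthonormal frame $Y^j_1,\dots,Y^j_d$. Form $\G_j$ by appending to $\G_{j-1}$ all the functions $Y^j_ig$ with $g\in\G_{j-1}$. Since $\sum_g(Y^j_ig)^2=1$, every function in every $\G_j$ is bounded by $1$ on $E$.

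The matrix expressing $Y^j$ in terms of $X$ is triangular. Let $B^j$ be its block diagonal part, and take $B=B^N$. Each $Y^N_i$ has Euclidean length at most $\rho$, which gives the third estimate in \eqref{three}.

For a word $I$ of length $m\le N$, put $Y_I=Y^m_{i_1}Y^{m-1}_{i_2}\cdots Y^1_{i_m}$. Then $|Y_Ig_j|\le1$ on $E$. By \eqref{flat}, the identity in \eqref{expand} may be differentiated any number of times at almost every point of $E$. At such points, if $w(\I)=q$,
\[ |Y_\I\Phi|=\Big|\sum_{j_1,\dots,j_k}(Y_{I_1}g_{j_1})\cdots(Y_{I_k}g_{j_k})\,\Phi(p_{j_1},\dots,p_{j_k})\Big|\le D^k\Sc(E). \]
Because $\mathfrak g_j\le\mathfrak g_N$ for $j\le N$, the triangular matrix expressing $Y^N$ in terms of $Y^j$ has entries bounded by $1$. Hence $B=K^jB^j$, where $K^j\in G_w$ has entries bounded by $1$. By \eqref{tensor} and the remark after it, every entry of $B\A$ is a linear combination of the quantities $Y_\I\Phi$ with $w(\I)=q$, with coefficients bounded by $1$. This proves the first estimate.

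The measure $|\det B|^{-1}\nu_X$ is the Riemannian volume of $\mathfrak g_N$. By the Cauchy--Binet formula,
\[ \int_E\frac{d\nu_X}{|\det B|}\le\sum_{g\in(\G_{N-1})^d}\int_E|\det\partial_xg|\,dx. \]
Each map $g$ sends $E$ into $[-1,1]^d$. By the area formula, it remains to choose $U$, independently of $E$, so that each equation $g(x)=y$ has a bounded number of solutions in $U$ with $\det\partial_xg\ne0$.

The map $g$ depends on $E$ only through the parameter $a=(\ell_1,\dots,\ell_D,p,\rho)$, and it is smooth in $(x,a)$ for $\rho>0$. Let $\Xi(x)$ list $x$ together with the derivatives up to order $N$ of $F$ and of the coefficients of $X$. The construction uses only differentiation, arithmetic operations and square roots. So the set
\[ \{(x,a,y):g(x;a)=y,\ \det\partial_xg(x;a)\ne0\} \]
is defined by a semialgebraic condition on $(\Xi(x),a,y)$ which depends only on $d,D,N$ and on the positions of the components of $g$ in $\G_{N-1}$. Its fiber over each $x$ is a graph over a set of parameters $a$.

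Apply Lemma \ref{bezout} below, with $\pi(x,a,y)=(a,y)$, to each of the finitely many $g$ in turn. This yields an open set $U$ on which the number of solutions is bounded for almost every $(a,y)$. Nondegenerate solutions persist under small changes of $(a,y)$, so the bound holds for every $(a,y)$. If $F$ and $X$ are polynomial, the displayed set is itself semialgebraic over any ball in $V$, and the number of isolated points in its fibers is uniformly bounded without any shrinking.
\end{proof}

Suppose in addition that $\A(x)$ satisfies \eqref{stable} uniformly on $U$. The first and third estimates in \eqref{three} give $|\det B|^s\lesssim\Sc(E)(\diam E)^\gamma$ almost everywhere on $E$. The second then gives
\begin{equation}\label{gain}
|E|\lesssim\Sc(E)^{1/s}(\diam E)^{\gamma/s}\qquad\text{for all compact }E\subset U.
\end{equation}
Similarly, if $q=s|w|$, the first two estimates and the definition \eqref{mux} give
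\begin{equation}\label{muxbound}
\mu_X(E)\le C^{1+1/s}\,\Sc(E)^{1/s}\qquad\text{for all compact }E\subset U.
\end{equation}

\subsection{Proof of Parts \ref{suff} and \ref{max} of Theorem \ref{main}}

Work in a coordinate chart contained in the given open subset of $\M_\alpha$, and take the negligible sets to be the meager ones. Suppose that a type $\B$ occurs for a frame $X$. The relatively closed set $\{x:\B_x(X)\subset\B\}$ is not meager, so it contains a nonempty open set $V$. Then $\delta(\B)\le\delta(X|_V)\le s$. Thus Lemma \ref{extremal} applies, and provides $\gamma,X,w,q,A$.

The set where $X$ has order at least $q$ is relatively closed and contains $A$. Its boundary is meager, so some point of $A$ lies in its interior. By Lemma \ref{HM}, the inequality \eqref{stable} holds uniformly near that point. Apply Lemma \ref{diff} in a small neighborhood of the point to obtain $U$. Since $U$ is bounded, \eqref{gain} proves Part \ref{suff}.

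Suppose that $\gamma=0$. Then $w\cdot\beta\ge s|w|$ on $\N(X|_U)$, and $(s,\dots,s)\in\N(X|_U)$ because $\delta(X|_U)\le s$. So this point lies on the face where $w\cdot\beta$ is minimal, which is compact because all $w_i>0$. The density in \eqref{mux} is bounded below by \eqref{stable}, and bounded above by its value at $B=I$. The measure $\mu_X$ is admissible by \eqref{muxbound} and maximal by Lemma \ref{cover}. The constants depend only on $d,k,D$, since $(s,w)$ belongs to a finite set. This is alternative (a).

Suppose that $\gamma>0$, and let $X'$ be a frame on an open subset of $U$. Some type contained in $\B(X')$ occurs, so Lemma \ref{extremal}(i) gives
\[ \min_{\beta\in\N(X')}w'\cdot\beta\le\tau(w')<s|w'| \]
for every weight $w'$. Each compact face of $\N(X')$ is the set of minimizers of some weight. Hence $(s,\dots,s)$ lies on no compact face.

Now fix $0<\epsilon<\gamma/s$. Applying \eqref{gain} on dyadic shells shows that, for every $x\in U$, the measure $|y-x|^{-\epsilon}dy$ on $U$ is admissible. On the other hand, any admissible $\mu$ is locally finite, so at almost every $x$ it gives mass $O(r^d)$ to the ball of radius $r$ about $x$. For such $x$, no multiple of $\mu$ dominates $|y-x|^{-\epsilon}dy$. This is alternative (b). \qed

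\section{Necessity}\label{necsec}

Given an admissible measure, Lemma \ref{extremal} will produce a semistable tensor at a single point, possibly on a submanifold of lower dimension. We must show that this restricts all frames on all nearby open sets. We first pass to a polynomial model, then complexify it, and finally apply a semicontinuity theorem which holds over $\C$.

\subsection{A polynomial model}

In this subsection and the next, $X,w,q,\gamma$ satisfy (ii) and (iii) of Lemma \ref{extremal} at a point $x_0$. We work in the coordinates $t$ given by $\phi_{x_0}$ and write $r^wt=(r^{w_1}t_1,\dots,r^{w_d}t_d)$. The monomial $t^\beta$ has weight $w\cdot\beta$. The following is a version of the nilpotent approximation of \cite{RS,NSW}.

\begin{lemma}\label{model}
As $r\to0$, the functions $r^{-q}\Phi(r^wt^1,\dots,r^wt^k)$ converge in $C^\infty_{\rm loc}$ to a polynomial map $P$. There is a polynomial frame $\hat X$ near the origin such that $\hat X_\I P\equiv0$ when $w(\I)<q$, and $\hat X_\I P\equiv\A(x_0)_\I$ when $w(\I)=q$.
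\end{lemma}
\begin{proof}
The Taylor series of $\Phi$ has no monomials of weight less than $q$. So the limit $P$ exists and equals the part of weight $q$.

We claim that each functional $g\mapsto X_Ig(x_0)$ is a linear combination of the functionals $\partial_t^\beta g(0)$ with $w\cdot\beta\le w(I)$. Interchanging two adjacent letters $i,j$ changes $X_I$ by an operator $\sum_lX_{I'}\,c_{ij}^lX_lX_{I''}$. The terms with $w_l>w_i+w_j$ contribute nothing at $x_0$, by flatness. The others are combinations of shorter words of weight at most $w(I)$. By induction on the length, we may therefore put the letters in the order $X_d^{\beta_d}\cdots X_1^{\beta_1}$, which proves the claim.

Write $X_i=\sum_la_{il}\partial_{t_l}$, so that $a_{il}=X_it_l$. The claim, applied to $g=t_l$, shows that $\partial^\beta a_{il}(0)=0$ if $w\cdot\beta+w_i<w_l$. Hence the rescaled fields $\sum_lr^{w_i-w_l}a_{il}(r^wt)\partial_{t_l}$ converge in $C^\infty_{\rm loc}$ to polynomial fields $\hat X_i$. These equal $\partial_{t_i}$ at the origin. Finally,
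\[ \hat X_\I P(t)=\lim_{r\to0}r^{w(\I)-q}(X_\I\Phi)(r^wt). \]
This limit is zero for $w(\I)<q$, again by flatness, and it is $\A(x_0)_\I$ for $w(\I)=q$.
\end{proof}

\subsection{Complexification and log canonical thresholds}

For a polynomial map $T$ on $(\C^d)^k$ and an integer $m\ge k$, let $T^{[m]}(z_1,\dots,z_m)$ be the list of all the values $T(z_{j_1},\dots,z_{j_k})$. Define
\[ \lct_m(T)=\sup\{c\ge0:|T^{[m]}|^{-2c}\text{ is integrable near }0\}, \]
with $\lct_m(0)=0$. This is the log canonical threshold at the origin of the ideal generated by the components of $T^{[m]}$. It is unchanged by multiplying $T$ by a nonzero constant, by adding coordinates on which $T$ does not depend, and by applying to each $z_j$ the same local biholomorphism fixing $0$.

The log canonical threshold at a point is lower semicontinuous, for the Zariski topology, in algebraic families of ideals; see \cite[Section 4]{M} and \cite{DK}. We use this theorem in the following form: for all $N,m,c$,
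\begin{equation}\label{semi}
\{T:\deg T\le N,\ \lct_m(T)>c\}\quad\text{is Zariski open.}
\end{equation}

\begin{lemma}\label{complex}
There is an integer $D_0$ such that the model $P$ satisfies $\lct_m(P)\ge(m-D_0)/s$ for all large $m$.
\end{lemma}
\begin{proof}
Let $F_0(z)$ be the vector of all monomials of degree at most $\deg P$, and let $D_0$ be its length. Then $P$ is a multilinear function of $F_0(z_1),\dots,F_0(z_k)$. Regard $\C^d$ as $\R^{2d}$, and consider the real frame consisting of the fields $\hat X_i$ and $\sqrt{-1}\hat X_i$, both of weight $w_i$. Since $P$ is holomorphic, this frame has order at least $q$ near the origin and a constant curvature tensor $\A'$. We show that $\A'$ is $(s/2,\gamma)$-semistable. Write $\A=\A(x_0)$.

Let $B'\in G_{(w,w)}$. Write it in $2d\times d$ blocks as $(B_1\ B_2)$, and put $W=B_1+\sqrt{-1}B_2$ and $H=W^*W$. The matrix $H$ is Hermitian and block diagonal, and
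\[ \|B'\A'\|^2=\langle H\A,\A\rangle,\qquad\|H\|\lesssim\|B'\|^2,\qquad\det H\ge|\det(W\ \overline W)|=2^d|\det B'|. \]
The last inequality follows from the Laplace expansion, the Cauchy--Schwarz inequality and the Cauchy--Binet formula.

Let $R=\operatorname{Re}H$, and write $H=R^{1/2}\Gamma^2R^{1/2}$ with $\Gamma=(I+\sqrt{-1}\Sigma)^{1/2}$ and $\Sigma$ real and antisymmetric. Then $\Gamma\overline\Gamma=(I+\Sigma^2)^{1/2}$ is real and positive, with norm at most $1$. Thus $B=(\Gamma\overline\Gamma)^{1/2}R^{1/2}$ belongs to $G_w$ and satisfies $(\det B)^2=\det H$ and $\|B\|^2\le\|H\|$. Since the array $R^{1/2}\A$ is real,
\[ \|B\A\|^2=\langle\overline\Gamma R^{1/2}\A,\Gamma R^{1/2}\A\rangle\le\|\Gamma R^{1/2}\A\|^2=\langle H\A,\A\rangle. \]
Applying \eqref{stable} to $B$ gives $\|B'\A'\|\gtrsim|\det B'|^{s/2}\|B'\|^{-\gamma}$, as claimed.

By the polynomial case of Lemma \ref{diff} and \eqref{gain}, there is a closed ball $\Omega\subset\C^d$ about the origin such that
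\begin{equation}\label{cx}
|E|\lesssim\sup_{E^k}|P|^{2/s}\qquad\text{for all compact }E\subset\Omega.
\end{equation}
Suppose that $z\in\Omega^m$ and $|P^{[m]}(z)|\le\lambda$. By maximizing a determinant, we can choose a set $J$ of $D_0$ indices such that every $F_0(z_i)$ is a combination of the $F_0(z_j)$, $j\in J$, with coefficients of modulus at most $1$. Fix $J$ and the points $z_j$ with $j\in J$. The points of $\Omega$ at which $F_0$ has such a representation form a compact set $E$ with $\sup_{E^k}|P|\le D_0^k\lambda$, and all the other $z_i$ lie in $E$. By \eqref{cx} and Fubini's theorem,
\[ |\{z\in\Omega^m:|P^{[m]}(z)|\le\lambda\}|\le C_m\lambda^{2(m-D_0)/s}. \]
Hence $|P^{[m]}|^{-2c}$ is integrable on $\Omega^m$ whenever $c<(m-D_0)/s$.
\end{proof}

\subsection{Proof of Parts \ref{nec} and \ref{analytic} of Theorem \ref{main}}

Let $\mu$ be a nonzero admissible measure concentrated on a Borel set $\M'$. We will find a point $x_0\in\M'$ with $h(x_0)\le s$. Part \ref{nec} then follows by restricting a given admissible measure to $\M\setminus\M_\alpha$.

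Choose an embedded submanifold $Z\subset\M$ of the least possible dimension $d'$ with $\mu(Z)>0$. Points have measure zero because $\Phi$ vanishes on the diagonal, so $d'\ge1$. We work on $Z$ and take the negligible sets to be the $\mu$-null sets. By minimality, these include all hypersurfaces of $Z$.

Suppose that a frame on $Z$ has type $\B$ at some points, where $\delta(\B)>s$. Choose $w$ with $\min_{\beta\in\B}w\cdot\beta>s|w|$, and take $q=s|w|$. By Lemma \ref{short}, at the generic points of this type the frame has order at least $q$ and $\A=0$. By Lemma \ref{cover}, these points form a $\mu$-null set. So the hypothesis of Lemma \ref{extremal} holds on $Z$. Apply that lemma to obtain $X,w,q,\gamma,A$, and pick $x_0\in A\cap\M'$. Let $P$ and $D_0$ be given by Lemmas \ref{model} and \ref{complex}, applied on $Z$.

For each of the finitely many possible types $\B$ on $\M$ with $\delta(\B)>s$, fix a weight $w^\B$ with integer entries and an integer $q_\B$ such that
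\[ s|w^\B|<q_\B\le\min_{\beta\in\B}w^\B\cdot\beta. \]
Choose $m$ so large that
\[ c:=m\max_\B\frac{|w^\B|}{q_\B}<\frac{m-D_0}s, \]
and choose an integer $N$ larger than $q$ and all the $q_\B$. Fix any coordinate chart of $\M$ containing $x_0$. For $x$ in the chart, let $T_x$ be the Taylor polynomial of degree $N$ of $\Phi(x+z_1,\dots,x+z_k)$ at $z=0$.

We first show that $\lct_m(T_{x_0})>c$. Extend the exponential coordinates on $Z$ to coordinates on $\M$ in which $Z=\{t_{d'+1}=\dots=t_d=0\}$, and give the new coordinates weight $q+1$. Let $\psi$ be the Taylor polynomial of degree $N$ of the map $t\mapsto z$. Applying $\psi$ in each variable gives a polynomial $T_{x_0}\circ\psi$ with the same $N$-jet as $\Phi$ in the coordinates $t$. Every monomial of degree greater than $N$, and every monomial involving a new coordinate, has weight greater than $q$. Therefore
\[ r^{-q}(T_{x_0}\circ\psi)(r^wt^1,\dots,r^wt^k)\longrightarrow P \]
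coefficientwise as $r\to0$. The polynomials on the left all have threshold $\lct_m(T_{x_0})$. By Lemma \ref{complex} and \eqref{semi}, this threshold exceeds $c$. A second application of \eqref{semi} shows that
\[ V=\{x:\lct_m(T_x)>c\} \]
is an open neighborhood of $x_0$ in $\M$.

Next let $X'$ be any frame on $\M$ whose domain meets $V$. We show that $\delta(X')\le s$. Choose a point $x\in V$ which is generic for $X'$, put $\B=\B_x(X')$, and suppose that $\delta(\B)>s$. By Lemma \ref{short}, $X'$ has order at least $q_\B$ at $x$ with respect to $w^\B$. Let $\psi'$ be the Taylor polynomial of degree $N$ of $\phi_x-x$, where $\phi_x$ is formed using $X'$. Then $T_x\circ\psi'$ has no monomials of weight less than $q_\B$. Consequently $|(T_x\circ\psi')^{[m]}|\lesssim r^{q_\B}$ on the product of $m$ copies of the polydisc $\{|t_i|\le r^{w^\B_i}\}$. This product has volume comparable to $r^{2m|w^\B|}$. Letting $r\to0$ gives
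\[ \lct_m(T_x)\le m|w^\B|/q_\B\le c, \]
contrary to $x\in V$. Thus $\delta(X')\le\delta(\B)\le s$. It follows that $h(x_0)\le s$, and Part \ref{nec} is proved.

For Part \ref{analytic}, consider a connected analytic chart which meets $\M_\alpha$. By Part \ref{suff}, it carries a nonzero admissible measure, so the argument above applies with $x_0$ in this chart. The map $x\mapsto T_x$ is real analytic. By \eqref{semi}, the complement of $V$ is a proper analytic subset of the chart, so $V$ is dense in it. Every frame in the chart therefore has $\delta\le s$, and the whole chart lies in $\M_\alpha$. Thus $\M_\alpha$ is both open and closed for every $\alpha$, and $h$ is constant. \qed

\subsection{Proof of Corollary \ref{cor} and examples}

Let $X$ be a coordinate frame, and take $w=(1,\dots,1)$, $q=Q$ and $s=Q/d$. A nonzero determinant $\det(\partial^{\beta_1}f,\dots,\partial^{\beta_n}f)$ requires distinct multiindices. So $X$ has order at least $Q$ everywhere, and $h\ge Q/d$. Apart from signs, repetitions and zeros, the entries of $\A$ are those of the affine curvature tensor of \cite{G1}. Hence $\mu_X$ is a dimensional constant times $\aff$.

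The density of $\aff$ is positive exactly where $\A$ is $(Q/d,0)$-semistable, and by Lemma \ref{HM} this is an open set. By \eqref{muxbound}, every nonempty open set contains a smaller one on which $\aff$ satisfies \eqref{oberlin} with $\alpha=d/Q$. This proves the last assertion of the corollary, and shows that $\aff\ne0$ implies $\alpha(\M)=d/Q$. Conversely, if $\alpha(\M)=d/Q$, then there is a nonzero admissible measure, and Lemma \ref{cover} shows that $\aff\ne0$. The gap $\epsilon_{d,n}$ exists because $h$ has only finitely many possible values. \qed

\begin{example}
Let $\Lambda\subset\Z^d_{\ge0}$ be a finite set which contains the unit vectors and is closed under decreasing coordinates. Let $f(t)=(t^\lambda)_{\lambda\in\Lambda\setminus\{0\}}$, and put $\beta=\sum_{\lambda\in\Lambda}\lambda$ and $s=\max_i\beta_i$. Since $\partial^\lambda f=0$ for $\lambda\notin\Lambda$, the coordinate frame has Newton polyhedron $\beta+[0,\infty)^d$. Hence $h\ge s$.

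Now take distinct weights and $q=w\cdot\beta$. Then $G_w$ consists of diagonal matrices, and $\|B\A\|$ is a constant times $\prod_i|B_{ii}|^{\beta_i}$. So \eqref{stable} holds with $\gamma=\sum_i(s-\beta_i)$. By \eqref{gain} and Theorem \ref{main}, $\alpha(\M)=1/\max_i\beta_i$.

For $\Lambda=\{0,1,2\}^2$ we obtain a surface in $\R^8$ with $\alpha(\M)=1/9$, while $d/Q=2/17$. Here $\aff=0$, but a largest measure exists at the critical exponent, namely Lebesgue measure. For the surface $(t_1,t_2,t_1^2,t_1t_2)$ we obtain $\alpha(\M)=1/4$ and $\gamma=2$, and alternative (b) holds.
\end{example}

\section{Appendix: Generic bounds on the number of solutions of smooth systems}\label{appendix}

Let $V\subset\R^d$ be open and nonempty. Call a set $Z\subset V\times\R^m$ \emph{tame} if
\[ Z=\{(x,a):(\Xi(x),a)\in S\} \]
for some smooth map $\Xi:V\to\R^\kappa$ and some semialgebraic set $S\subset\R^\kappa\times\R^m$. The fibers $Z_x$ are semialgebraic, but nothing is assumed about the dependence on $x$ beyond smoothness of $\Xi$. The proof below is a Rolle-type argument in the spirit of Khovanskii \cite{Kh}. It works because quantifier elimination is only ever applied to the variables $a$.

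\begin{lemma}\label{bezout}
Let $Z$ be tame, with $\dim Z_x\le j$ for all $x$, and let $\pi:\R^d\times\R^m\to\R^{d+j}$ be a projection onto some of the coordinates. There is a nonempty open set $U\subset V$ such that
\[ \#\{(x,a)\in Z:x\in U,\ \pi(x,a)=y\}\le C\qquad\text{for almost every }y, \]
where $C$ depends only on $S$ and $\pi$.
\end{lemma}
\begin{proof}
After a semialgebraic change of each $a$-coordinate, we may assume that $S\subset\R^\kappa\times(-1,1)^m$. To \emph{shrink} $V$ means to replace it by a nonempty open subset. Given a partition of $\R^\kappa$ into finitely many cells, the preimages of the cells under $\Xi$ are locally closed and cover $V$, so one of them has interior. We may therefore always shrink $V$ so that $\Xi(V)$ lies in one cell. Two standard results \cite[Chapters 2 and 9]{BCR} then have the following consequences.

First, by cylindrical decomposition into smooth cells, we may shrink $V$ so that a tame set with fibers of dimension at most $i$ is a finite union of tame smooth manifolds of dimension at most $d+i$, each projecting submersively to $V$.

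Second, by Hardt's triviality theorem and the triangulation theorem, we may shrink $V$ so that there are a finite simplicial complex $\mathcal T$ and a homeomorphism $\Theta$ from $V\times|\mathcal T|$ onto the fiberwise closure of $Z$, commuting with the projections to $V$. For each open simplex $\sigma$, the set $Z_\sigma=\Theta(V\times\sigma)$ is tame and has fibers of dimension $\dim\sigma$, and $Z$ is a union of some of these sets.

We use induction on the number $b$ of $a$-coordinates retained by $\pi$. If $b=0$, then $j=0$ and $\pi(x,a)=x$, and the finite fibers of $S$ have bounded cardinality. Suppose that $b\ge1$, and write $\pi=(\pi',a_1)$.

Decompose $Z$ into smooth manifolds. Those of dimension less than $d+j$ have null image under $\pi$. On each of the others, the critical points of $\pi$ have null image by Sard's theorem. They also form a tame set, once the first derivatives of $\Xi$ are appended to $\Xi$. We may thus assume that $Z$ is a manifold of dimension $d+j$, projecting submersively to $V$, on which $\pi$ is a local diffeomorphism.

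Choose $\mathcal T$ and $\Theta$ as above. Shrinking again, decompose every $Z_\sigma$ with $\dim\sigma<j$ into smooth manifolds. These sets have null image under $\pi$, so we need only count points in the sets $Z_\sigma$ with $\dim\sigma=j$. The latter are contained in $Z$, because the frontier of a semialgebraic set has smaller dimension than the set. They are open in $Z$ by invariance of domain.

Apply the induction hypothesis, shrinking $V$ each time, to the following pairs:
\begin{itemize}
\item each $Z_{\sigma'}$ with $\dim\sigma'=j-1$, with the projection $\pi'$;
\item the set $Z$, with the projection $(\pi',x_i)$, for each $x_i$ not retained by $\pi'$.
\end{itemize}
By Fubini's theorem we can then choose a closed rectangle $R\subset V$ such that, over each facet of $R$, almost every fiber of $\pi'$ contains at most $C$ points of $Z$. (If the facet lies in a level set of a coordinate retained by $\pi'$, almost every such fiber is empty.) Let $U$ be the interior of $R$.

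Fix a $j$-simplex $\sigma$. The set $\mathbb D=R\times\overline\sigma$ is a closed topological ball of dimension $d+j$. The map $\psi=\pi\circ\Theta$ is continuous on $\mathbb D$ and is a local homeomorphism on its interior. If $d+j=1$, it is injective there and we are done. Otherwise put $\psi'=\pi'\circ\Theta$ and consider the sphere $\partial\mathbb D$.

This sphere is the union of the products of $\sigma$ with the open facets of $R$, the products of $U$ with the open facets of $\sigma$, and a remainder. Under $\Theta$, each of these products becomes a finite union of smooth manifolds of dimension at most $d+j-1$. Those of dimension exactly $d+j-1$ correspond to open subsets of the sphere, by invariance of domain. The remainder is mapped into finitely many manifolds of smaller dimension. By Sard's theorem and the bounds already obtained, for almost every $y'$ the set
\[ \partial\mathbb D\cap(\psi')^{-1}(y') \]
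has a bounded number of points, and $\psi'|_{\partial\mathbb D}$ is a local homeomorphism at each of them.

Fix such a $y'$, and let $y=(y',y'')$ lie outside $\psi(\partial\mathbb D)$. This excludes only finitely many $y''$. The interior of $\mathbb D$ is connected, so all preimages of $y$ have the same local degree, either $1$ or $-1$. Their number is therefore the absolute value of the degree of
\[ \frac{\psi-y}{|\psi-y|}:\partial\mathbb D\to S^{d+j-1}. \]
The preimages of the pole $(0,\dots,0,1)$ under this map lie in $\partial\mathbb D\cap(\psi')^{-1}(y')$, and each has local degree $\pm1$. So the degree is bounded. Summing over $\sigma$ proves the estimate.

Every semialgebraic set used in the argument is determined by $S$, $\pi$ and finitely many choices of a cell from a finite list. Hence $C$ can be taken independent of $\Xi$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
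\bibitem{CLMP} Z. Cao, J. Li, C. Miao and Y. Pang, Weighted $L^2$ restriction and comparison of nondegeneracy conditions for quadratic manifolds of arbitrary codimensions, arXiv:2506.18657.
\bibitem{DK} J.-P. Demailly and J. Koll\'ar, Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001).
\bibitem{DMV} S. Dendrinos, A. Mustata and M. Vitturi, A restricted 2-plane transform related to Fourier restriction for surfaces of codimension 2, arXiv:2209.15530.
\bibitem{FO} K. Fujita and Y. Odaka, On the K-stability of Fano varieties and anticanonical divisors, \emph{Tohoku Math. J.} 70 (2018).
\bibitem{G1} P. T. Gressman, On the Oberlin affine curvature condition, \emph{Duke Math. J.} 168 (2019); arXiv:1709.01903.
\bibitem{G2} P. T. Gressman, Geometric averaging operators and nonconcentration inequalities, \emph{Anal. PDE} 15 (2022); arXiv:1906.04599.
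\bibitem{G3} P. T. Gressman, Local curvature of maximally nondegenerate Radon-like transforms, arXiv:2303.03325.
\bibitem{G4} P. T. Gressman, Generalized sublevel estimates for form-valued functions and related results for Radon-like transforms, arXiv:2407.18860.
\bibitem{K} G. R. Kempf, Instability in invariant theory, \emph{Ann. of Math.} 108 (1978).
\bibitem{Kh} A. G. Khovanskii, \emph{Fewnomials}, American Mathematical Society, 1991.
\bibitem{M} M. Musta\c t\u a, Singularities of pairs via jet schemes, \emph{J. Amer. Math. Soc.} 15 (2002); arXiv:math/0102201.
\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, Balls and metrics defined by vector fields I: Basic properties, \emph{Acta Math.} 155 (1985).
\bibitem{O1} D. M. Oberlin, Convolution with measures on hypersurfaces, \emph{Math. Proc. Cambridge Philos. Soc.} 129 (2000).
\bibitem{O2} D. M. Oberlin, Affine dimension: measuring the vestiges of curvature, \emph{Michigan Math. J.} 51 (2003).
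\bibitem{RS} L. P. Rothschild and E. M. Stein, Hypoelliptic differential operators and nilpotent groups, \emph{Acta Math.} 137 (1976).
\bibitem{Sj} P. Sj\"olin, Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$, \emph{Studia Math.} 51 (1974).
\bibitem{TW} T. Tao and J. Wright, $L^p$ improving bounds for averages along curves, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{V} A. N. Varchenko, Newton polyhedra and estimation of oscillating integrals, \emph{Funct. Anal. Appl.} 10 (1976).
\end{thebibliography}

\end{document}
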